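\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\ft}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\1}{\mathbf 1}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\title{Degree two $L$-functions at the zeros of trigonometric polynomials}
\author{Claude}
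\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be any cuspidal newform, holomorphic or Maass. We prove that $L(\frac12+i\gamma,f)\neq0$ for a positive proportion of the zeros $\gamma$ of any trigonometric polynomial, and in particular on a positive proportion of every arithmetic progression. We also find the asymptotics of the fourth moment of the Riemann zeta function over the zeros of a real-rooted trigonometric polynomial. Both results follow from a formula for the second moment of a degree two $L$-function twisted by $y^{it}$, with a power saving that is uniform over all real $y>0$. Its proof rests on the effective Ratner theorem of Lindenstrauss, Mohammadi and Wang.
\end{abstract}

\maketitle

\section{Introduction}

The zeros of an $L$-function are expected to avoid rigid subsets of the critical line, such as arithmetic progressions. For fixed $a>0$ and $b\in\R$, Martin and Ng \cite{MN} showed that $\zeta(\frac12+i(an+b))\ne0$ for $\gg N/\log N$ integers $n\le N$. Li and Radziwi\l\l\ \cite{LR} removed the logarithm:
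\begin{equation}\label{eq:LR}
\#\{N\le n\le 2N:\zeta(\tfrac12+i(an+b))\neq0\}\ge(\tfrac13+o(1))N.
\end{equation}
On the Riemann hypothesis, Ford, Soundararajan and Zaharescu \cite{FSZ} obtained $\frac12$ in place of $\frac13$. Recently Gon\c calves, Kerr, Klurman and Vedana \cite{GKKV} used crystalline measures to extend \eqref{eq:LR} to the zero set of any real-rooted trigonometric polynomial.

The proofs in \cite{LR,GKKV} compare a discrete second moment of $\zeta$ with the continuous one; see also \cite{Kob}. For the discrete fourth moment, Good \cite{Good} obtained asymptotics to the right of the critical line.

\subsection{From degree one to degree two}

Continuous second moments are also understood for $L$-functions of degree two, even with a mollifier (see \cite{AT}). This raises the following question.
\begin{quote}
\emph{Can the second moment of a degree two $L$-function be sampled on a set of bounded density, and is the $L$-function nonzero on a positive proportion of that set?}
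\end{quote}
After Poisson summation one meets sums such as
\begin{equation}\label{eq:line}
\sum_{m,n\asymp T,\ |m-yn|\le1}\lambda(m)\ov{\lambda(n)},
\end{equation}
where $\lambda(n)$ are the Dirichlet coefficients and $y$ is a real number over which we have no control. In degree one the trivial bound for the corresponding sum has a power of $T$ to spare. In degree two it has none, and shifted convolution estimates apply only when $y$ is very close to a fraction of small height.

Throughout, a \emph{newform} is a normalized cuspidal Hecke newform, holomorphic or Maass, of any level and nebentypus. A trigonometric polynomial is a finite sum $P(z)=\sum_ja_je^{2\pi i\nu_jz}$ with real $\nu_j$. It is \emph{real-rooted} if all its zeros are real. We assume that $P$ is not identically zero and has a zero, and we count zeros with multiplicity.

Our first result answers the question.

\begin{theorem}\label{thm:main}
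For every $q\geq1$ there is $\kappa(q)>0$ such that, for every newform $f$ of level $q$ and every real-rooted trigonometric polynomial $P$,
\[
\liminf_{T\to\infty}\frac{\#\{\gamma\in[T,2T]:P(\gamma)=0,\ L(\frac12+i\gamma,f)\ne0\}}{\#\{\gamma\in[T,2T]:P(\gamma)=0\}}\ge\kappa(q).
\]
\end{theorem}

We know of no earlier positive proportion result in degree two, even for a single form on a single progression. The constant $\kappa(q)$ is small, and we do not compute it.

Our second result concerns $\zeta$ itself. Let $c(\xi)$ be the coefficients of the summation formula \eqref{eq:KS} for $P$, and let $\beta$ be the multiplicative function with $\beta(p^j)=1+j\frac{p-1}{p+1}$.

\begin{theorem}\label{thm:fourth}
For every real-rooted trigonometric polynomial $P$,
\[
\sum_{\substack{T\le\gamma\le2T\\P(\gamma)=0}}|\zeta(\tfrac12+i\gamma)|^4=(\mathfrak S_P+o(1))\frac{T\log^4T}{2\pi^2},\qquad
\mathfrak S_P=\sum_{(h,k)=1}c\Big(\frac{\log(k/h)}{2\pi}\Big)\frac{\beta(hk)}{\sqrt{hk}}.
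\]
Moreover, there is $c_0>0$ such that for every $\p\in C_c^\infty((0,\infty))$,
\begin{equation}\label{eq:integers}
\sum_{n\in\Z}|\zeta(\tfrac12+in)|^4\p\Big(\frac nT\Big)=\int_\R|\zeta(\tfrac12+it)|^4\p\Big(\frac tT\Big)dt+O\big(T^{1-c_0/(\log\log T)^2}\big).
\end{equation}
\end{theorem}

Both theorems come from the next one. The polynomials $Q_{h,k}$ in it are the usual main terms of twisted moments, and are recalled in Section~\ref{sec:L}.

\begin{theorem}\label{thm:twist}
Let $L(s)=L(s,f)$ for a newform $f$ of level $q$, or let $L(s)=\zeta(s)^2$ and $q=1$. There is $\delta=\delta(q)>0$ such that for every $\p\in C_c^\infty((0,\infty))$, uniformly for all real $y>0$,
\begin{align*}
I(y)&:=\int_\R|L(\tfrac12+it)|^2y^{it}\p\Big(\frac tT\Big)dt\\
&=\sum_{\substack{(h,k)=1\\hk\le\sqrt T}}\frac1{\sqrt{hk}}\int_\R Q_{h,k}(\log t)\Big(\frac{yk}h\Big)^{it}\p\Big(\frac tT\Big)dt+O(T^{1-\delta}).
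\end{align*}
\end{theorem}

The point is that $y$ is unrestricted. By comparison, the twisted fourth moment of Hughes and Young \cite{HY} saves a power of $T$ for $y=h/k$ with $hk\le T^{2/7-\ep}$.

If the proportion is allowed to depend on $P$, real-rootedness can be dropped.

\begin{corollary}
For every newform $f$ and every trigonometric polynomial $P$, a positive proportion of the zeros $z$ of $P$ with $T\le\Re z\le2T$ satisfy $L(\frac12+iz,f)\ne0$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} we may suppose that $P$ has a nonreal zero. There are $O(T)$ zeros with $T\le\Re z\le2T$. By almost periodicity and Rouch\'e's theorem, $\gg T$ distinct ones stay a fixed distance from the real axis. By the density theorem of \cite{BLTZ} and the functional equation, $L(s,f)$ has only $o(T)$ zeros up to height $2T$ that stay a fixed distance from the critical line.
\end{proof}

\subsection{Remarks about the proofs}

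We deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:twist} by mollification, as in \cite{LR,GKKV}. The power saving is what permits a mollifier of length $T^\theta$.

To prove Theorem~\ref{thm:twist}, we write \eqref{eq:line} as an integral of automorphic forms along a unipotent orbit in a product of two modular surfaces. This way of encoding shifted sums is familiar from \cite{BH}. Blomer and Michel \cite{BM} proved that such pairs of horocycles equidistribute for $y\in[1,2]$, without a power saving in general. Burrin \cite{Bur} gave a proof of qualitative equidistribution through Ratner's theorem. Blomer and Michel also raised the possibility of applying the effective results of Lindenstrauss, Mohammadi and Wang \cite{LMW}, and noted a difficulty with the injectivity radius.

We need a power saving, for horocycles whose lengths may differ by a power of $T$, and for unbounded test functions. We obtain it from \cite[Theorem~1.2]{LMW}. A linearization argument in the style of Dani and Margulis \cite{DM} shows that the only obstruction is a very good rational approximation to $y$. The same approximations control simultaneous excursions into the two cusps, as happens for quadratic forms of signature $(2,2)$ in \cite{EMM}.

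\section{Preliminaries}

We write $e(x)=e^{2\pi ix}$ and $\ft G(\xi)=\int G(x)e(-x\xi)\,dx$. Implied constants may depend on $L$, $P$ and the fixed weight functions. A quantity is \emph{negligible} if it is $O_A(T^{-A})$ for every $A$.

\subsection{Crystalline measures and sampling}

Let $P$ be real-rooted. By the theorems of Kurasov--Sarnak \cite{KS} and Alon--Cohen--Vinzant \cite{ACV}, in the form recorded in \cite[Section~2.1]{GKKV}, there are coefficients $c(\xi)$ supported on a discrete set such that
\begin{equation}\label{eq:KS}
\sum_{P(\gamma)=0}G(\gamma)=\sum_\xi c(\xi)\ft G(\xi),\qquad \sum_{|\xi|\le x}|c(\xi)|\ll x^{O(1)}\quad(x\ge1),
\end{equation}
for all Schwartz functions $G$. Also $c(0)>0$, and $P$ has $(c(0)+o(1))T$ zeros in $[T,2T]$.

\begin{lemma}\label{lem:sample}
Let $G_T\in C_c^\infty(\R)$ satisfy $\|G_T^{(j)}\|_1\ll_jT^C$ for all $j$, with $C$ fixed. Then the frequencies $|\xi|>T^\ep$ contribute negligibly to \eqref{eq:KS}. Suppose also that $\ft G_T(\xi)\ll e^{-|\xi|}+T^{-\sigma}$ for some $\sigma>0$, and that $\ft G_T(\xi)\to g(\xi)$ for each $\xi$. Then $\sum_{P(\gamma)=0}G_T(\gamma)\to\sum_\xi c(\xi)g(\xi)$.
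\end{lemma}

\begin{proof}
The first claim follows from $\ft G_T(\xi)\ll_jT^C|\xi|^{-j}$. Summed over $|\xi|\le T^\ep$, the term $T^{-\sigma}$ contributes $o(1)$ if $\ep$ is small. Dominated convergence applies to the rest.
\end{proof}

In our applications the derivative bounds follow from Cauchy's formula and the polynomial growth of $L$. We always put $y=e^{-2\pi\xi}$, so that $\max(y,1/y)^{-1/4}\le e^{-|\xi|}$.

Distinct reduced fractions $h/k$ with $hk\le T^{3/4}$ have logarithms $\gg T^{-3/4}$ apart. So at most one of them satisfies $|\log(yk/h)|\le T^{-4/5}$, and we call it \emph{the fraction near $y$}. For all the others, $\int(\log t)^j(yk/h)^{it}\p(t/T)\,dt$ is negligible. The fraction near $y$ has $hk\gg\max(y,1/y)$. If $y$ is fixed and rational, this fraction equals $y$ for large $T$. If $y$ is fixed and irrational, then $hk\to\infty$ with $T$.

\subsection{$L$-functions of degree two}\label{sec:L}

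Let $L$ be as in Theorem~\ref{thm:twist}. Write $L(s)=\sum\lambda(n)n^{-s}$ and $1/L(s)=\sum\mu_L(n)n^{-s}$. The local roots satisfy $|\alpha_1(p)|,|\alpha_2(p)|\le p^{7/64}$ by \cite{KiSa}, so
\[
\lambda(n),\ \mu_L(n)\ll n^{1/9}.
\]
For a function $\Phi$ put $\Phi^*(s)=\ov{\Phi(\bar s)}$. Let $L_\infty$ be the gamma factor, including $q^{s/2}$. The functional equation gives, in the usual way \cite[Section~5.2]{IK}, for $t\asymp T$ and up to a negligible error,
\begin{equation}\label{eq:AFE}
|L(\tfrac12+it)|^2=2\sum_{m,n\ge1}\frac{\lambda(m)\ov{\lambda(n)}}{\sqrt{mn}}\Big(\frac nm\Big)^{it}V(mn,t),
\end{equation}
where
\[
V(x,t)=\frac1{2\pi i}\int_{(2)}\frac{L_\infty(\frac12+z+it)L^*_\infty(\frac12+z-it)}{|L_\infty(\frac12+it)|^2}x^{-z}e^{z^2}\frac{dz}z .
\]
By Stirling's formula, $x^it^j\partial_x^i\partial_t^jV\ll_{i,j,A}(1+x/T^2)^{-A}$.

Let $Z(s)=\sum|\lambda(n)|^2n^{-s}$. Its Euler factors are
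\[
Z_p(s)=(1-|\alpha_1\alpha_2|^2p^{-2s})\prod_{i,j}(1-\alpha_i\ov{\alpha_j}p^{-s})^{-1}.
\]
Define $B_n(s)$, multiplicative in $n$, by
\[
B_{p^j}(s)=Z_p(s)^{-1}\sum_{i\ge0}\lambda(p^{i+j})\ov{\lambda(p^i)}p^{-is}.
\]
For $\Re s\ge\frac12$ we have $B_n(s)\ll n^{7/64+\ep}$ and $B_p(s)=\lambda(p)+O(p^{1/3-\Re s})$. For coprime $h,k$,
\begin{equation}\label{eq:diag}
\sum_{l\ge1}\lambda(hl)\ov{\lambda(kl)}\,l^{-s}=Z(s)B_h(s)B_k^*(s).
\end{equation}
Put $\beta(n)=B_n(1)$. For $L=\zeta^2$ this is the function in Theorem~\ref{thm:fourth}.

In the cuspidal case, Rankin--Selberg theory shows that $Z$ is holomorphic and of polynomial growth in $\Re s>\frac12$, apart from a simple pole at $1$. We define
\begin{equation}\label{eq:Q}
Q_{h,k}(\log t)=2\Res_{z=0}\ \frac{Z(1+2z)B_h(1+2z)B_k^*(1+2z)}{z}\Big(\frac{qt^2}{4\pi^2hk}\Big)^z.
\end{equation}
For $L=\zeta^2$, we let $Q_{h,k}(\log t)$ be the limit of the six-term main term in \cite[Theorem~1.1]{HY} (with $h$ and $k$ interchanged) as the shifts tend to zero. The limit is computed by the contour integral of \cite[Lemma~2.5.1]{CFKRS}.

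In both cases $Q_{h,k}$ has degree at most $d$, its coefficients are $O((hk)^{1/9})$, and its coefficient of degree $d$ is $C_L\beta(h)\ov{\beta(k)}$. For cusp forms, $d=1$ and $C_L=2\Res_{s=1}Z(s)$. For $\zeta^2$, $d=4$ and $C_L=1/(2\pi^2)$.

\subsection{Discrete first and second mollified moments}

Let $L=L(\cdot,f)$. We may assume that $\delta\le1/25$ in Theorem~\ref{thm:twist}. Put $\theta=\delta/4$ and $X=T^\theta$. Fix a real $\omega\in C_c^\infty((-1,1))$ with $\omega(0)=1$, and set
\[
\cM(s)=\sum_{n\le X}\frac{b(n)}{n^s},\qquad b(n)=\mu_L(n)\,\omega\Big(\frac{\log n}{\log X}\Big),\qquad C_\omega=1+\frac2\theta\int_0^1\omega'(x)^2dx .
\]

\begin{proposition}[The mollified moments]\label{prop:moments}
For $\p\in C_c^\infty((1,2))$,
\begin{align}
\frac1T\sum_{P(\gamma)=0}L\cM(\tfrac12+i\gamma)\,\p(\gamma/T)&\longrightarrow c(0)\ft\p(0),\label{eq:first}\\
\frac1T\sum_{P(\gamma)=0}|L\cM(\tfrac12+i\gamma)|^2\p(\gamma/T)&\longrightarrow c(0)\ft\p(0)C_\omega.\label{eq:second}
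\end{align}
\end{proposition}

Take $0\le\p\le1$. By Cauchy--Schwarz, the lower limit in Theorem~\ref{thm:main} is at least $\ft\p(0)/C_\omega$. We can make $\ft\p(0)$ and $\int_0^1\omega'^2$ arbitrarily close to $1$. Hence Theorem~\ref{thm:main} holds with $\kappa(q)=\theta/(2+\theta)$.

We prove \eqref{eq:first} in Section~\ref{sec:first}, and deduce \eqref{eq:second} from Theorem~\ref{thm:twist} in Section~\ref{sec:second}. Theorem~\ref{thm:twist} is proved in Sections~\ref{sec:twist} and~\ref{sec:dyn}.

\section{The first moment}\label{sec:first}

The following lemma also holds for $L=\zeta^2$, and will be used again later.

\begin{lemma}\label{lem:long}
Let $U$ be supported in a fixed compact subset of $(0,\infty)^2$, with all derivatives bounded. Uniformly for $T^{3/2}\le M\le T^4$ and $y>0$,
\[
\sum_m\frac{\lambda(m)}{\sqrt m}\int_\R\Big(\frac ym\Big)^{it}U\Big(\frac mM,\frac tT\Big)dt\ll T^{7/8}.
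\]
\end{lemma}

\begin{proof}
Let $\widetilde U(z,\tau)$ be the Mellin transform in the first variable. It decays rapidly in vertical strips, together with its derivative in $\tau$. Apply Mellin inversion and move the contour; the pole in the case $L=\zeta^2$ contributes negligibly. The sum becomes
\[
\frac1{2\pi i}\int_{(-3/4)}M^z\int_\R L(\tfrac12+z+it)\,y^{it}\,\widetilde U(z,t/T)\,dt\,dz ,
\]
and we may restrict to $|\Im z|\le T^{1/2}$. For $\tau\asymp T$, the functional equation and Stirling's formula give
\[
L(-\tfrac14+i\tau)=\tau^{3/2}e^{i\Phi(\tau)}\big(C+O(1/\tau)\big)\sum_l\ov{\lambda(l)}\,l^{-5/4+i\tau},\qquad|\Phi''(\tau)|\asymp1/T .
\]
The series converges absolutely. By the second derivative test the inner integral is $O_A(T^2|z|^{-A})$. The total is $\ll M^{-3/4}T^2\le T^{7/8}$.
\end{proof}

Fix a smooth $\chi$ that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $t\asymp T$ we have $L(\frac12+it)=\sum\lambda(m)m^{-1/2-it}\chi(m/M_0)$ up to a negligible error, whenever $M_0\asymp T^3$. A dyadic decomposition and Lemma~\ref{lem:long} let us replace $M_0$ by $T^{3/2}$. This gives
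\[
\frac1T\int_\R L\cM(\tfrac12+it)y^{it}\p\Big(\frac tT\Big)dt=\sum_{j\le2T^{3/2}X}\frac{a_j}{\sqrt j}\,\ft\p\Big(\frac T{2\pi}\log\frac jy\Big)+O(T^{-1/8}X\log T),
\]
where $a_j=\sum_{mn=j}\lambda(m)\chi(m/T^{3/2})b(n)\ll j^{1/9}$.

The sum on the right is negligible unless $\frac12\le y\le4T^{3/2}X$. In that range it is $\ll y^{-7/18}(1+y/T)$. Since $X\le T^{1/100}$, the right side is always $\ll\max(y,1/y)^{-1/4}+T^{-1/20}$. For fixed $j$ we have $a_j\to(\lambda*\mu_L)(j)=\1_{j=1}$. So for fixed $y$ the right side tends to $\ft\p(0)\1_{y=1}$. Lemma~\ref{lem:sample} now gives \eqref{eq:first}.

\section{The second moment}\label{sec:second}

Put $J(y)=T^{-1}\int|L\cM(\frac12+it)|^2y^{it}\p(t/T)\,dt$. By Lemma~\ref{lem:sample}, \eqref{eq:second} follows if we show that
\begin{equation}\label{eq:J}
J(y)\ll\max(y,1/y)^{-1/4}+T^{-\delta/2},\qquad J(y)\to C_\omega\ft\p(0)\1_{y=1}\ \text{ for fixed }y.
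\end{equation}

\subsection*{Step 1: Applying Theorem~\ref{thm:twist}}
We have $TJ(y)=\sum_{m,n}b(m)\ov{b(n)}(mn)^{-1/2}I(yn/m)$. Insert Theorem~\ref{thm:twist}. The errors contribute $O(X^2T^{-\delta})=O(T^{-\delta/2})$ to $J(y)$.

Group the main terms by the reduced fraction $r/s=hm/(kn)$. Here $rs\le X^2\sqrt T$, so only the fraction $r/s$ near $y$ matters. If $rs>T^{1/4}$, then $hk\ge T^{1/4}X^{-2}$ and the contribution is $O(T^{-1/20})$. If $rs\le T^{1/4}$, the condition $hk\le\sqrt T$ holds automatically, and the contribution is
\[
\frac1T\int_\R\mathcal F(r,s,t)\Big(\frac{ys}r\Big)^{it}\p\Big(\frac tT\Big)dt,\qquad
\mathcal F(r,s,t)=\sum_{m,n}\frac{b(m)\ov{b(n)}}{\sqrt{mn}}\,\frac{Q_{h,k}(\log t)}{\sqrt{hk}}.
\]
In the last sum, $h/k$ denotes $rn/(sm)$ in lowest terms. Thus \eqref{eq:J} follows from the statements
\begin{equation}\label{eq:F}
\mathcal F(r,s,t)\ll(rs)^{-1/4},\qquad\mathcal F(r,s,t)\to C_\omega\1_{rs=1}\ \text{ for fixed }r,s,
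\end{equation}
both uniformly for $T\le t\le2T$.

\subsection*{Step 2: An Euler product}
We treat the smooth weight as in \cite[Appendix~D]{GT}. Write $\omega(x)=\int g(\tau)e^{-(1+i\tau)x}d\tau$ with $g$ a Schwartz function, and put $z_j=(1+i\tau_j)/\log X$ for $j=1,2$. By \eqref{eq:Q},
\begin{equation}\label{eq:Fint}
\mathcal F(r,s,t)=\iint g(\tau_1)g(\tau_2)\,\frac1{\pi i}\oint Z(1+2z)\,E\,\Big(\frac{qt^2}{4\pi^2}\Big)^z\frac{dz}z\,d\tau_1d\tau_2 .
\end{equation}
The contour is the circle $|z|=1/(2\log X)$, and
\[
E=\sum_{m,n}\frac{\mu_L(m)\ov{\mu_L(n)}}{m^{1/2+z_1}n^{1/2+z_2}}\cdot\frac{B_h(1+2z)B_k^*(1+2z)}{(hk)^{1/2+z}}=\prod_pE_p .
\]
The local estimates below show that this series converges absolutely on the contour.

Let $j$ be the $p$-adic valuation of $r/s$. The factor $E_p$ is a sum over $m=p^a$ and $n=p^b$ with $0\le a,b\le2$, and the $p$-adic valuation of $h/k$ is then $j+b-a$. In the region $|\Re z|,|\Re z_1|,|\Re z_2|\le1/100$, each term is $O(p^{-(a+b+|j+b-a|)/3})$. Hence $E_p\ll p^{-|j|/3}$, and for $j=0$,
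\[
E_p=1+|\lambda(p)|^2\big(p^{-1-z_1-z_2}-p^{-1-z-z_1}-p^{-1-z-z_2}\big)+O(p^{-4/3}).
\]
Also $Z_p(w)^{\pm1}=1\pm|\lambda(p)|^2p^{-w}+O(p^{-4/3})$ for $\Re w\ge49/50$. It follows that
\[
E=\frac{Z(1+z_1+z_2)}{Z(1+z+z_1)Z(1+z+z_2)}\,A_{r,s}(z,z_1,z_2),
\]
where $A_{r,s}$ is holomorphic and $O((rs)^{-1/4})$ in the region above.

We evaluate $A_{r,s}$ at the origin. Let $\ell(w)=\sum_i\lambda(p^i)p^{-i/2}w^i$ for $|w|=1$. By the definition of $B$, the value of $Z_p(1)E_p$ at the origin is the coefficient of $w^j$ in $|\ell(w)|^2\,|1/\ell(w)|^2=1$. Therefore $A_{r,s}(0,0,0)=\1_{rs=1}$.

\subsection*{Step 3: Passing to the limit}
We claim that the integrand
\[
\frac{Z(1+2z)Z(1+z_1+z_2)}{Z(1+z+z_1)Z(1+z+z_2)}
\]
is $O((1+|\tau_1|+|\tau_2|)^8)$. If $|\tau_1|,|\tau_2|\le\sqrt{\log T}$, this follows from the simple pole of $Z$. Otherwise it follows from $Z(1+2z)\ll\log T$ and the bound $|Z(w)|^{\pm1}\ll Z(\Re w)$ for $\Re w>1$. Since $t^{2z}\ll1$ on the contour, the bound in \eqref{eq:F} follows.

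Now fix $r$ and $s$. Put $z=w/\log X$ and $w_j=1+i\tau_j$. By dominated convergence, \eqref{eq:Fint} tends to $\1_{rs=1}$ times
\[
\iint g(\tau_1)g(\tau_2)\Res_{w=0}\frac{(w+w_1)(w+w_2)}{w^2(w_1+w_2)}e^{2w/\theta}\,d\tau_1d\tau_2
=\iint g(\tau_1)g(\tau_2)\Big(1+\frac2\theta\frac{w_1w_2}{w_1+w_2}\Big)d\tau_1d\tau_2 .
\]
This equals $\omega(0)^2+\frac2\theta\int_0^\infty\omega'^2=C_\omega$, which completes the proof of \eqref{eq:F}.

\section{Proof of Theorem~\ref{thm:twist}}\label{sec:twist}

Let $0<\eta\le1/100$ be a small absolute constant, chosen in Step~2, and put $H=T^\eta$. Call $y$ \emph{major} if there are coprime positive integers $h,k$ with
\[
hk\le H,\qquad|\log(yk/h)|\le H/T .
\]
Otherwise call $y$ \emph{minor}.

For major $y$, only this fraction contributes more than negligibly to the main term in Theorem~\ref{thm:twist}. For minor $y$ the main term is $O(TH^{-1/3})$, so in that case we must show that $I(y)\ll T^{1-\delta}$.

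\subsection*{Step 1: Dyadic pieces}
Put
\[
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(v)=\begin{pmatrix}v^{1/2}&0\\0&v^{-1/2}\end{pmatrix},\qquad\Gamma=\Gamma_1(q).
\]
Let $F$ be the lift to $\Gamma\backslash\SL_2(\R)$ of the newform dual to $f$. If $L=\zeta^2$, let $F$ be the lift of the completed Eisenstein series at $s=\frac12$. In both cases $F$ is integrable with mean zero, and
\begin{equation}\label{eq:Fourier}
F(u(x)a(v))=\sum_{m\ge1}\frac{\ov{\lambda(m)}}{\sqrt m}W(mv)e(mx)+\sum_{m\le0}F_m(v)e(mx).
\end{equation}
Here $W$ is a real Whittaker function, and it does not vanish on some interval $[v_0,\infty)$.

Take a smooth partition of unity $\sum_{N\in2^\Z}\rho(n/N)=1$, with $\rho$ supported in $[4v_0,16v_0]$. Let $\tilde\rho$ be smooth, supported in $[v_0,64v_0]$, and equal to $1$ on $[2v_0,32v_0]$. Insert \eqref{eq:AFE} and this partition into $I(y)$, and put
\[
M=yN.
\]
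Integration by parts in $t$ shows that we may insert the factor $\tilde\rho(m/M)$. By the decay of $V$, we may also assume that $MN\le T^{2+\eta/20}$. Up to a negligible error, $I(y)$ is then a sum of $O(\log T)$ pieces
\begin{equation}\label{eq:piece}
I_N=\sum_{m,n}\frac{\lambda(m)\ov{\lambda(n)}}{\sqrt{mn}}\int_\R\Big(\frac{ny}m\Big)^{it}U\Big(\frac mM,\frac nN,\frac tT\Big)dt ,
\end{equation}
where $U(v,w,\tau)=2\tilde\rho(v)\rho(w)\p(\tau)V(MNvw,T\tau)$ has bounded derivatives.

Write $v=m/M$ and $w=n/N$, so that $ny/m=w/v$. The logarithmic mean $\Lambda=(v-w)/\log(v/w)$ is smooth and positive. The substitution $t=2\pi\Lambda x$ gives the exact identity
\begin{equation}\label{eq:linear}
\int_\R\Big(\frac wv\Big)^{it}U\Big(v,w,\frac tT\Big)dt=\int_\R e\big(-x(v-w)\big)U_1\Big(v,w,\frac xT\Big)dx .
\end{equation}
Here $U_1(v,w,\tau)=2\pi\Lambda\,U(v,w,2\pi\Lambda\tau)$. It has bounded derivatives and is supported in a fixed compact subset of $[v_0,\infty)^2\times(0,\infty)$.

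\subsection*{Step 2: Major $y$}
We absorb $(yk/h)^{it}$ into the weight $\p(t/T)$. Then $y=h/k$, and derivatives of order $j$ of $\p$, $U$ and $U_1$ are $O(H^j)$. We claim that
\begin{equation}\label{eq:major}
I(h/k)=\frac1{\sqrt{hk}}\int_\R Q_{h,k}(\log t)\p(t/T)\,dt+O(H^{O(1)}T^{4/5}),
\end{equation}
where the exponent of $H$ is absolute. Taking $\eta$ small then makes the error $O(T^{9/10})$.

For $L=\zeta^2$ this is \cite[Theorem~1.1]{HY} with $T_0=T/H$, whose error term is $O(T^{3/4+\ep}(hk)^{7/8}H^{9/4})$. Our weight is a linear combination of boundedly many nonnegative weights of the kind allowed there.

For cusp forms, consider first the terms with $km=hn$ in \eqref{eq:AFE}. We sum them using \eqref{eq:diag} and move the contour in $V$ to $\Re z=-1/5$. By Stirling's formula they give the main term in \eqref{eq:major}, with an error $O(T^{3/5})$.

For the other terms we use Blomer's shifted convolution bound \cite[Theorem~1.3]{Bl}, in the form of \cite[Proposition~2.1]{BM}. Suppose that $G$ is supported on $m\asymp M$ and $n\asymp N$, and that $G^{(i,j)}\ll(H/M)^i(H/N)^j$. That result implies
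\[
\sum_{1\le|l|\le K}\Big|\sum_{km-hn=l}\lambda(m)\ov{\lambda(n)}G(m,n)\Big|\ll H^{O(1)}K(kM+hN)^{1/2+7/64+\ep}.
\]
In \eqref{eq:piece} we have $kM=hN=\sqrt{hkMN}$, and only $l=km-hn\ll kMH^2/T$ contributes more than negligibly. In \eqref{eq:linear} the phase depends only on $v-w=l/(kM)$, so the bound applies for each fixed $x$. The terms with $l\ne0$ therefore contribute
\[
\ll H^{O(1)}\frac T{\sqrt{MN}}\cdot\frac{kM}T\,(kM)^{5/8}\ll H^{O(1)}T^{5/8}
\]
to $I_N$. This proves \eqref{eq:major}.

\subsection*{Step 3: Minor $y$ and small $N$}
From now on $y$ is minor. By complex conjugation we may assume that $y\ge1$, so $M\ge N$. Suppose that $N<T^{\eta/10}$.

If $M\ge T^{3/2}$, we apply Lemma~\ref{lem:long} for each $n$ and get $I_N\ll NT^{7/8}$.

Now let $M<T^{3/2}$. The integral in \eqref{eq:piece} is $\ll_AT(1+T|\log(ny/m)|)^{-A}$. Since $y$ is minor, it is negligible when $mn\le H$. So we may assume that $MN\gg H$, and then
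\[
I_N\ll T(MN)^{-7/18}N(1+M/T)\ll T^{1-7\eta/18+\eta/10}+(MN)^{11/18}\ll T^{1-\eta/4}.
\]

\subsection*{Step 4: Minor $y$ and large $N$}
Suppose that $N\ge T^{\eta/10}$. Since $W\neq0$ on $[v_0,\infty)$, Fourier inversion gives, for all real $v$ and $w$,
\[
\frac{U_1(v,w,\tau)}{W(v)W(w)}=\iint\psi(r_1,r_2,\tau)e(-r_1v+r_2w)\,dr_1dr_2 ,
\]
where the left side is taken to be zero outside the support of $U_1$. Both $\psi$ and $\partial_\tau\psi$ are $O_A((1+|r_1|+|r_2|)^{-A})$. They vanish unless $\tau$ lies in a fixed interval $[2c_1,c_2]$ with $c_1>0$.

Put
\[
g_M(x)=a(1/M)u(x)=u(x/M)a(1/M).
\]
By \eqref{eq:Fourier}, \eqref{eq:piece} and \eqref{eq:linear},
\[
I_N=\iiint\psi(r_1,r_2,x/T)\,\ov{F(g_M(x)u(r_1))}\,F(g_N(x)u(r_2))\,dx\,dr_1dr_2 .
\]
The nonpositive frequencies in \eqref{eq:Fourier} are removed by the integrals over $r_1$ and $r_2$. We integrate by parts in $x$ and apply the next proposition with $\cI=[c_1T,x]$. This gives $I_N\ll T^{1-\delta'}$ and completes the proof of Theorem~\ref{thm:twist}.

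\begin{proposition}\label{prop:corr}
There are $\delta',B>0$, depending only on $q$, with the following property. Fix $0<c_1<c_2$, and suppose that
\begin{equation}\label{eq:range}
T^{\eta/10}\le N\le M,\qquad MN\le T^{2+\eta/20},\qquad y=M/N\text{ is minor}.
\end{equation}
Then for every interval $\cI\subset[c_1T,c_2T]$ of length at least $c_1T$,
\[
\int_\cI\ov{F(g_M(x)u(r_1))}\,F(g_N(x)u(r_2))\,dx\ll(1+|r_1|+|r_2|)^BT^{1-\delta'}.
\]
\end{proposition}

\section{Proof of Proposition~\ref{prop:corr}}\label{sec:dyn}

We assume \eqref{eq:range} throughout. In particular $M\le T^{2-\eta/20}$. For $g\in\SL_2(\R)$ let
\[
\hgt(g)=\max_{0\ne\mathbf v\in\Z^2}|\mathbf vg|^{-2}.
\]
This is the height of $gi$ in the standard fundamental domain, so $\hgt(g)>\frac12$. We write $\hgt_M(x)=\hgt(g_M(x))$.

\subsection*{Step 1: Excursions into the cusps}
Let $x\in\cI$ and $1\le S\le T^{\eta/50}$. For suitable integers $b$ and $c\ge0$, not both zero,
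\begin{equation}\label{eq:ht}
\hgt\big(g_M(x)a(S)\big)^{-1}=\frac{c^2S}M+\frac{(cx-bM)^2}{MS}<2 .
\end{equation}
Since $M/S>2$, we have $c\ge1$. Since $MS=o(T^2)$, we have $b\asymp cT/M$, and in particular $b\ge1$.

If the height exceeds $Y$, then $c<\sqrt{M/(SY)}$ and $|x-bM/c|<\sqrt{MS/Y}/c$. Summing over $b$ and $c$ gives
\begin{equation}\label{eq:nondiv}
\big|\{x\in\cI:\hgt(g_M(x)a(S))>Y\}\big|\ll T/Y .
\end{equation}
As $\hgt_M\le M$, it follows that $\int_\cI\hgt_M(x)\,dx\ll T\log T$. All of this also holds with $N$ in place of $M$.

Eisenstein series are not square integrable, so we need a joint estimate as well.

\begin{lemma}\label{lem:cusp}
For $Y\ge1$,
\[
\frac1T\int_\cI\sqrt{\hgt_M(x)\hgt_N(x)}\;\1_{\hgt_M(x)\hgt_N(x)\ge Y/2}\,dx\ll T^\ep\big(Y^{-1/2}+H^{-1/2}\big).
\]
\end{lemma}

\begin{proof}
Let $(b,c)$ and $(b',c')$ be the pairs in \eqref{eq:ht} for $M$ and $N$, with $S=1$. Split into $O(\log^4T)$ dyadic ranges
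\[
c\asymp C,\quad c'\asymp C',\quad1+|x-bM/c|\asymp K,\quad1+|x-b'N/c'|\asymp K'.
\]
On such a range the square root is $\asymp\sqrt{MN}/(CC'KK')$, and we may assume that this is $\gg Y^{1/2}$. Each quadruple $(b,c,b',c')$ accounts for a set of $x$ of measure $O(\min(K,K'))$.

Put $K^*=\max(K,K')$, $m=b'c$ and $n=bc'$. Then $m/n\asymp y$, and
\begin{equation}\label{eq:body}
|n|\ll CC'T/M,\qquad|m-yn|\ll K^*CC'/N .
\end{equation}
Let $\mathcal N$ be the number of pairs $(m,n)$ that occur. By the divisor bound, the range contributes
\[
\ll T^\ep\,\mathcal N\,\frac{\sqrt{MN}}{TCC'K^*}.
\]

The region \eqref{eq:body} is a symmetric convex body. If it contains two linearly independent integer points, then $\mathcal N$ is bounded by a constant times its area. The contribution is then $\ll T^\ep CC'/\sqrt{MN}\ll T^\ep Y^{-1/2}$.

Otherwise all the pairs are multiples of one primitive vector $(h,k)$, with $h,k\geq1$ and $h/k\asymp y$. Then
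\[
\mathcal N\ll\min\Big(\frac{CC'T}{Mk},\ \frac{K^*CC'}{N|h-yk|}\Big).
\]
The contribution is therefore
\[
\ll T^\ep\min\Big(\frac1{k\sqrt y},\ \frac{\sqrt y}{T|h-yk|}\Big)\ll\frac{T^\ep}{\sqrt{hk}\,\big(1+T|\log(yk/h)|\big)}\ll T^\ep H^{-1/2},
\]
because $y$ is minor.
\end{proof}

\subsection*{Step 2: The effective Ratner theorem}
Let $G=\SL_2(\R)\times\SL_2(\R)$ and $\mathcal X=(\Gamma\times\Gamma)\backslash G$. We give $\mathcal X$ its invariant probability measure and the metric induced by a left-invariant metric on $G$. Let $G_\Delta\cong\SL_2(\R)$ be the diagonal subgroup. The elements $u(x)$ and $a(S)$ act through $G_\Delta$, and $\|\cdot\|$ is the maximum norm on matrices. The following is \cite[Theorem~1.2]{LMW}, written for the right action.

\begin{theorem}[Lindenstrauss--Mohammadi--Wang]\label{thm:LMW}
There are $A,R_0\ge1$ and $\kappa_0>0$, depending only on $\mathcal X$, with the following property. Let $\mathsf p\in\mathcal X$, let $R\ge R_0$, and let $\cI$ be an interval of length $|\cI|\ge R^A$. Then at least one of the following holds.
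\begin{enumerate}
\item[(i)] For all $\phi\in C_c^\infty(\mathcal X)$,
\[
\Big|\frac1{|\cI|}\int_\cI\phi(\mathsf p\,u(x))\,dx-\int_{\mathcal X}\phi\Big|\le\mathcal S(\phi)R^{-\kappa_0},
\]
where $\mathcal S$ is a fixed Sobolev norm.
\item[(ii)] There is a periodic $G_\Delta$-orbit $\mathcal O$ of volume at most $R^A$ such that, for every $x_0\in\cI$, some $g\in G$ with $\|g\|\le R^A$ satisfies
\[
\operatorname{dist}(\mathsf p\,u(x),\mathcal Og)\le R^A\big(|x-x_0|/|\cI|\big)^{1/A}\quad\text{for all }x\in\cI.
\]
\item[(iii)] For all $x\in\cI$ and $R\le S\le|\cI|$, the injectivity radius at $\mathsf p\,u(x)a(S)$ is at most $R^A/S$.
\end{enumerate}
\end{theorem}

The constants do not depend on $\mathsf p$. This matters, since our base point may lie deep in the cusp.

\begin{lemma}\label{lem:equi}
Let $\mathsf p=(\Gamma a(1/M),\Gamma a(1/N))$ and $R=T^{\eta/(100A^2)}$. For large $T$, alternative \textup{(i)} holds.
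\end{lemma}

\begin{proof}
Take $S=R^{A+1}\le T^{\eta/50}$. By \eqref{eq:nondiv} there is $x\in\cI$ for which both components of $\mathsf p\,u(x)a(S)$ have bounded height. The injectivity radius there is $\gg1$, so (iii) fails.

Suppose that (ii) holds. We will show that $y$ is major.

The orbit $\mathcal O$ is a Hecke correspondence. Indeed, if $(\Gamma h_1,\Gamma h_2)\in\mathcal O$, then $h_1h_2^{-1}$ commensurates $\Gamma$. So $h_1h_2^{-1}=D^{-1/2}\alpha$, where $\alpha$ is a primitive integer matrix whose determinant $D\geq1$ depends only on $\mathcal O$. The volume of $\mathcal O$ is comparable to the index of $\SL_2(\Z)\cap\alpha\SL_2(\Z)\alpha^{-1}$ in $\SL_2(\Z)$. This index is at least $D$, so $D\ll R^A$.

Put $\Delta=T^{1-\eta/2}$. By Step~1 there is an interval $\cJ\subset\cI$ of length $\Delta$ with
\[
\int_\cJ\hgt_N(x)\,dx\ll\Delta\log T .
\]
Apply (ii) with $x_0\in\cJ$, and write $g=(g_1,g_2)$. For $x\in\cJ$ the distance in (ii) is $\ll R^AT^{-\eta/(2A)}=R^{-49A}$. For integer matrices $\alpha$ of determinant $D$, define
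\[
p_\alpha(x)=\big\|D^{-1/2}g_M(x)^{-1}\alpha\,g_N(x)-g_1^{-1}g_2\big\| .
\]
Since $\|g_1^{-1}g_2\|\ll R^{2A}$, we conclude that
\begin{equation}\label{eq:cover}
\text{for every }x\in\cJ\text{ there is }\alpha\text{ with }p_\alpha(x)\ll R^{-47A}.
\end{equation}

Let $\cJ_\alpha=\{x\in\cJ:p_\alpha(x)\le R^{-2A}\}$. We first bound the overlap of these sets. The matrices $\alpha$ form at most $D^2$ cosets $\alpha\SL_2(\Z)$. If $x\in\cJ_\alpha\cap\cJ_{\alpha\sigma}$ with $\sigma\in\SL_2(\Z)$, then $\|g_N(x)^{-1}\sigma g_N(x)\|\ll1$. The number of such $\sigma$ is $O(\hgt_N(x))$. Therefore
\begin{equation}\label{eq:overlap}
\sum_\alpha|\cJ_\alpha|\ll D^2\int_\cJ\hgt_N(x)\,dx\ll R^{2A}\Delta\log T .
\end{equation}

Next we claim that $\cJ_\alpha=\cJ$ for some $\alpha$. Suppose not. Each $p_\alpha$ is the maximum of the absolute values of four polynomials of degree at most $2$. On each component of $\cJ_\alpha$, one of these polynomials reaches the absolute value $R^{-2A}$. By the Remez inequality, the part of $\cJ_\alpha$ where $p_\alpha\ll R^{-47A}$ has measure $\ll R^{-22A}|\cJ_\alpha|$. Then \eqref{eq:cover} and \eqref{eq:overlap} give $\Delta\ll R^{-20A}\Delta\log T$, which is false for large $T$. This proves the claim.

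Let $\alpha=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be a matrix with $\cJ_\alpha=\cJ$. The upper right entry of $g_M(x)^{-1}\alpha\,g_N(x)$ is
\[
b\sqrt{MN}+\Big(a\sqrt y-\frac d{\sqrt y}\Big)x-\frac c{\sqrt{MN}}\,x^2 ,
\]
and it varies by $O(\sqrt D)$ on $\cJ$. Hence $|c|\ll\sqrt{DMN}\,\Delta^{-2}=o(1)$, so $c=0$ and $ad=D$. The linear coefficient now satisfies $|a\sqrt y-d/\sqrt y|\ll\sqrt D/\Delta$. Equivalently,
\[
|\log(ya/d)|\ll T^{-1+\eta/2}.
\]
Since $ad=D\le H$, this makes $y$ major, contrary to \eqref{eq:range}.
\end{proof}

\subsection*{Step 3: Truncation}
Put $r=1+|r_1|+|r_2|$ and $F_j(g)=F(gu(r_j))$. Each $F_j$ has mean zero. By the Fourier expansions at the cusps, $F_j$ and each of its derivatives is
\[
\ll r^{O(1)}\hgt(g)^{1/2}\log(3\hgt(g)).
\]
With $\chi$ as in Section~\ref{sec:first} and $Y\ge2$, define
\[
\phi(g,g')=\ov{F_1(g)}F_2(g')\,\chi(\hgt(g)/Y)\,\chi(\hgt(g')/Y).
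\]
Then $\phi\in C_c^\infty(\mathcal X)$, and $\mathcal S(\phi)\ll(rY)^{B_1}$ for some $B_1=B_1(q)\geq1$. The set where $\hgt>Y$ has measure $O(1/Y)$, so $\int_{\mathcal X}\phi\ll r^{O(1)}Y^{-1/3}$.

The integrand in Proposition~\ref{prop:corr} equals $\phi(\mathsf p\,u(x))$ unless $\hgt_M(x)\hgt_N(x)\ge Y/2$. By Lemmas~\ref{lem:cusp} and~\ref{lem:equi}, the integral is therefore
\[
\ll r^{O(1)}\,T\Big(Y^{B_1}R^{-\kappa_0}+Y^{-1/3}+T^\ep Y^{-1/2}+T^\ep H^{-1/2}\Big).
\]
Taking $Y=R^{\kappa_0/(2B_1)}$ and $\ep$ small proves Proposition~\ref{prop:corr}. \qed

\section{Proof of Theorem~\ref{thm:fourth}}

Let $L$ be as in Theorem~\ref{thm:twist}, and put
\[
G_T(t)=\frac{|L(\frac12+it)|^2\p(t/T)}{T\log^dT}.
\]
In Theorem~\ref{thm:twist} only the fraction near $y=e^{-2\pi\xi}$ matters. Hence $\ft G_T(\xi)\ll e^{-|\xi|}+T^{-\delta}$. For fixed $\xi$, the limit of $\ft G_T(\xi)$ is $C_L\ft\p(0)\beta(h)\ov{\beta(k)}/\sqrt{hk}$ if $y=h/k$ in lowest terms, and is $0$ if $y$ is irrational.

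We apply Lemma~\ref{lem:sample} and approximate $\1_{[1,2]}$ from above and below by functions $\p$. This gives
\[
\lim_{T\to\infty}\frac1{T\log^dT}\sum_{\substack{T\le\gamma\le2T\\P(\gamma)=0}}|L(\tfrac12+i\gamma)|^2=C_L\sum_{(h,k)=1}c\Big(\frac{\log(k/h)}{2\pi}\Big)\frac{\beta(h)\ov{\beta(k)}}{\sqrt{hk}} .
\]
For $L=\zeta^2$ this is the first assertion. For $L=L(\cdot,f)$ it is the corresponding formula for cusp forms.

For \eqref{eq:integers} we use Poisson summation, so that $c(\xi)=\1_{\xi\in\Z}$. The frequency $\xi=0$ gives the integral. By Lemma~\ref{lem:sample} and Theorem~\ref{thm:twist}, the other frequencies contribute $O(T^{1-\delta/2})$, together with the main terms coming from fractions $h/k$ near $e^{-2\pi\xi}$ with $hk\le\sqrt T$. Such fractions occur only for $|\xi|\ll\log T$, and each contributes $O(T(hk)^{-1/3}\log^4T)$.

Put $h_1=\max(h,k)$ and $k_1=\min(h,k)$, so that $|e^{2\pi|\xi|}-h_1/k_1|\ll T^{-3/10}$. As in \cite[Section~2]{LR}, we use Waldschmidt's bound \cite[p.~473]{Wa}:
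\[
\big|e^{2\pi|\xi|}-h_1/k_1\big|\ge\exp\big(-2^{72}\log(4|\xi|)\log h_1\log\log h_1\big).
\]
It gives $\log(hk)\gg\log T/(\log\log T)^2$, and \eqref{eq:integers} follows. \qed

\end{document}
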